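\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\RG}{\mathcal R}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{On regularity of the majority rule at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\keywords{Renormalization group, majority rule, Ising model, Gibbs measures}
\subjclass{82B28, 82B20, 60K35}

\begin{abstract}
We consider the majority rule renormalization of the two-dimensional Ising model. The renormalized Hamiltonian can fail to exist at low temperatures, and it is an old problem whether it exists at the critical point. We prove that it does, both for $2\times2$ blocks on the square lattice and for the Niemeijer--van Leeuwen blocks on the triangular lattice. Moreover, near the critical Ising Hamiltonian, one renormalization step is a holomorphic map between Banach spaces of exponentially decaying Hamiltonians.
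\end{abstract}
\maketitle

\section{Introduction}

Suppose the spins $\{\sigma_x\}$ are distributed according to a Gibbs measure of the Ising model on $\Z^2$, with Hamiltonian $H$. Divide the lattice into $2\times2$ cells and record for each cell $u$ only the sign $y_u$ held by the majority of its spins, deciding ties by a fair coin. In renormalization theory one assumes that the block spins $\{y_u\}$ are again governed by a Hamiltonian,
\begin{equation}\label{eq:formal}
e^{-H'(y)}=\sum_\sigma \mathbb P(y\,|\,\sigma)\,e^{-H(\sigma)},
\end{equation}
that $H'$ has rapidly decaying interactions, and that it depends analytically on $H$ even when $H$ is critical. Critical exponents have been computed from majority rules on this basis since the work of Niemeijer and van Leeuwen \cite{NvL} and Swendsen \cite{Sw}.

The sum in \eqref{eq:formal} is only formal, and Griffiths and Pearce \cite{GP} asked whether it defines a Hamiltonian in infinite volume. Van Enter, Fern\'andez and Sokal \cite{EFS} showed that in many cases it does not, and Kennedy \cite{K97} proved that the rule above fails in this way at low temperatures. The case that matters for applications remained: does $H'$ exist at the critical point? There are partial results and numerical evidence \cite{K93,CO,OL,K10}, but to our knowledge no proof has been given.

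We answer this question affirmatively. The critical point is given by $e^{4\beta_c}=3+2\sqrt2=5.828\ldots$, and we show that, whenever $e^{4\beta}\le6$, the map $H\mapsto H'$ is defined and holomorphic on a neighbourhood of the Ising Hamiltonian in a Banach space. The interactions of $H'$ decay exponentially, both in their diameter and in the number of spins. On the triangular lattice, where $e^{4\beta_c}=3$, the same holds for $e^{4\beta}<4$ and every external field.

Our starting point is the fibre approach, which Berghout and Verbitskiy \cite{BV} used for functions of Markov chains. The \emph{fibre} over $y$ is the set of all configurations with block spins $y$. If each fibre carries only one Gibbs measure, then these measures depend continuously on $y$. The conditional probabilities of the block spins are given by fibre averages, and so they are continuous too. For the majority rule the difficulty is to prove uniqueness on all fibres at once: they are disordered, frustrated systems with hard constraints, and at $\beta_c$ there is no small parameter. We follow the influence of a single boundary bond from cell to cell. In an environment where a cell transmits a disturbance well, the majority constraint makes that cell hard to disturb. This trade-off gives a contraction factor $11/12$, which can be checked by hand.

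The paper is arranged as follows. After the definitions, we review earlier results in Section \ref{sec:known}. In Section \ref{sec:cmd} we state the main theorem and adapt the fibre approach. The contraction is proved in Section \ref{sec:contraction}, and the main theorem in Sections \ref{sec:complex} and \ref{sec:ham}. The triangular lattice is treated in Section \ref{sec:examples}.

\subsection{Notation}
Let $d$ be the graph distance on $\Z^2$ and $B_r(v)$ the closed ball of radius $r$ around $v$. For a finite set $X$ put $\ell(X)=|X|+\diam X$, so that $\ell(X\cup Y)\le\ell(X)+\ell(Y)$ if $X\cap Y\neq\varnothing$. Let $E$ be a finite alphabet, and let $f$ be a function on $E^{\Z^2}$ with values in $\C^n$, which always carries the $\ell^1$-norm $|\cdot|$. For $u\in\Z^2$ and $t\ge0$ define
\[
\|f\|_{u,t}=\inf\Bigl\{\sum_{X\ni u}e^{t\ell(X)}\|f_X\|_\infty:\ f=\sum_{X\ni u}f_X\Bigr\},
\]
where $X$ runs over finite sets and $f_X$ depends only on the coordinates in $X$. We use three elementary facts, valid for $t>0$.
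\begin{itemize}
\item[(F1)] The scalar functions of finite norm form a commutative Banach algebra in which the local functions are dense. Its characters are therefore the point evaluations. Hence a function without zeros is invertible, and the principal logarithm is a holomorphic map on the open set of functions with positive real part.
\item[(F2)] A set which is bounded for $\|\cdot\|_{u,2t}$ is relatively compact for $\|\cdot\|_{u,t}$, since only finitely many $X\ni u$ have $\ell(X)$ below a given bound.
\item[(F3)] Changing the coordinate at $z$ changes $f$ by at most $2e^{-td(u,z)}\|f\|_{u,t}$.
\end{itemize}

\subsection{Hamiltonians and Gibbs measures}
Let $\Sigma=\{-1,1\}^{\Z^2}$, with shifts $T^x$. For $\lambda>0$, let $\F_\lambda$ be the space of functions $\varphi:\Sigma\to\C$ with $\|\varphi\|_\lambda:=\|\varphi\|_{0,\lambda}<\infty$. We regard $\varphi$ as the energy per site of the formal Hamiltonian $H=\sum_x\varphi\circ T^x$. Every translation invariant interaction with $\sum_{X\ni0}e^{\lambda\ell(X)}\|\Phi_X\|_\infty<\infty$ is included, by taking $\varphi=\sum_{X\ni0}\Phi_X/|X|$.

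By (F3), the change of $H$ under a change of finitely many spins is well defined and continuous. For real $\varphi$, let $\G(\varphi)$ be the set of Gibbs measures. These are characterized by their single-site conditional probabilities \cite[Theorem 1.33]{Ge}. Thus $\mu\in\G(\varphi)$ if and only if
\begin{equation}\label{eq:dlr}
\int f\,d\mu=\int f(\sigma^x)\,e^{H(\sigma)-H(\sigma^x)}\,\mu(d\sigma)
\end{equation}
for all $x$ and all continuous $f$, where $\sigma^x$ is $\sigma$ with the spin at $x$ reversed. The Ising model at inverse temperature $\beta\ge0$ corresponds to
\[
\varphi_\beta(\sigma)=-\beta\sigma_0(\sigma_{e_1}+\sigma_{e_2}).
\]

\subsection{The majority rule as a single block factor map}
The cell $u\in\Z^2$ consists of the sites $2u+\{0,1\}^2$. If $\sigma$ has law $\mu$, we write $\M\mu$ for the law of the block spins $y\in\Sigma$, with independent coins for different cells.

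Let $\xi_u$ be the set of positions in the cell $u$ at which the spin differs from $y_u$. It belongs to the alphabet $\A$ of subsets of $\{0,1\}^2$ with at most two elements. Pairs $(\sigma,y)$ compatible with the rule are then the points $\omega=(y,\xi)$ of the full shift
\[
\Omega=(\{-1,1\}\times\A)^{\Z^2}.
\]
The factor map is $\pi(\omega)=y$, and its fibres are $\Omega_y=\pi^{-1}(y)$. Put $q(\xi_u)=\frac12$ if $|\xi_u|=2$ and $q(\xi_u)=1$ otherwise, and let
\[
\widehat H(\omega)=H(\sigma(\omega))-\sum_u\log q(\xi_u).
\]
If $\mu\in\G(\varphi)$, then the joint law $\hat\mu$ of $(\sigma,y)$ is Gibbs for $\widehat H$. Conversely, under a Gibbs measure for $\widehat H$ the ties are decided by independent fair coins, and summing over the coins shows that the law of $\sigma$ lies in $\G(\varphi)$. Hence $\mu\mapsto\hat\mu$ is a bijection between the two sets of Gibbs measures.

\section{Properties of renormalized Ising measures}\label{sec:known}

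The results in this section provide context and are not used in the proofs.

\subsection{Away from the critical point}
The first existence theorems for $H'$ concern strong fields and high temperatures \cite{GP,Is}. For block averaging of the two-dimensional Ising model, every temperature above the critical one can be reached by taking sufficiently large blocks \cite{BCO}. Recent work on convergence to the trivial fixed points \cite{Arz} also stays away from criticality.

\subsection{Non-Gibbsian renormalized measures}
A phase transition on a single fibre can make the conditional probabilities of the block spins discontinuous. This mechanism was established in \cite{EFS} for many transformations, including the majority rule with $7\times7$ blocks. It also occurs for the rule studied here.

\begin{theorem}[Kennedy \cite{K97}]
For the $2\times2$ majority rule and sufficiently large $\beta$, the renormalized Ising measure is not Gibbs.
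\end{theorem}

\subsection{Near the critical point}
Haller and Kennedy showed that uniform exponential mixing on the fibres implies the existence of $H'$. They verified this hypothesis for two other transformations.

\begin{theorem}[Haller and Kennedy \cite{HK}]
The renormalized Hamiltonian exists for decimation with spacing $2$ on $\Z^2$ if $\beta<1.36\beta_c$. It also exists for the Kadanoff transformation with parameter $p$ on the triangular lattice, for a set of pairs $(\beta,p)$ which includes values $\beta>\beta_c$.
\end{theorem}

The majority rule is the limit $p\to\infty$ of the Kadanoff transformations and is not covered. For the $2\times2$ rule, Kennedy \cite{K93} gave a computer-assisted proof that three particular fibres remain in the high-temperature phase slightly beyond $\beta_c$. The Monte Carlo studies \cite{CO,OL} suggest that this is true of all fibres. The linearization of $H\mapsto H'$ was studied by Yin \cite{Yin} under a hypothesis of Haller--Kennedy type.

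\section{Continuous measure disintegrations}\label{sec:cmd}

Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose $0\le\beta\le\frac14\log6$ and $\lambda>0$. Then there exist $\varepsilon,\kappa>0$ and a bounded holomorphic map
\[
\RG:\{\varphi\in\F_\lambda:\|\varphi-\varphi_\beta\|_\lambda<\varepsilon\}\longrightarrow\F_\kappa
\]
with the following property. If $\varphi$ is real, then so is $\RG\varphi$, and the majority rule $\M$ maps $\G(\varphi)$ bijectively onto $\G(\RG\varphi)$.
\end{theorem}

Since $\beta_c=0.4406\ldots$ and $\frac14\log6=0.4479\ldots$, the critical point lies inside this range. In particular, the renormalized couplings are analytic functions of the temperature and the external field at the critical point.

We first define Gibbs measures on the fibres. For a finite set of cells $\Lambda$ and $\eta\in\A^\Lambda$, let $\omega^\eta$ be $\omega$ with $\xi_\Lambda$ replaced by $\eta$; the block spins are not changed. Put
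\[
Z_\Lambda(\omega)=\sum_\eta e^{\widehat H(\omega)-\widehat H(\omega^\eta)},\qquad
\gamma_\Lambda f(\omega)=\frac1{Z_\Lambda(\omega)}\sum_\eta e^{\widehat H(\omega)-\widehat H(\omega^\eta)}f(\omega^\eta).
\]
The function $\gamma_\Lambda f$ does not depend on $\xi_\Lambda$, and $\gamma_\Lambda\gamma_B=\gamma_\Lambda$ for $B\subset\Lambda$. These identities also hold for complex $\varphi$, as long as the partition functions have no zeros.

\begin{definition}
For real $\varphi$, a probability measure on $\Omega_y$ is called a fibre Gibbs measure if it is invariant under every $\gamma_\Lambda$.
\end{definition}

Let $F_u:\Omega\to\Omega$ reverse $y_u$ and keep $\xi$, so that all spins of the cell $u$ are reversed. Put $G_u=e^{\widehat H-\widehat H\circ F_u}$. The next theorem is the argument of \cite{BV} in our setting.

\begin{theorem}\label{thm:fibre}
Suppose $\varphi\in\F_\lambda$ is real and every fibre $\Omega_y$ carries exactly one fibre Gibbs measure $\mu_y$. Then the functions
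\begin{equation}\label{eq:g}
g_u(y)=\int_{\Omega_y}G_u\,d\mu_y
\end{equation}
are positive and continuous, and
\begin{equation}\label{eq:cocycle}
g_u(y)g_u(y^u)=1,\qquad g_u(y)g_v(y^u)=g_v(y)g_u(y^v).
\end{equation}
Moreover, $\M$ maps $\G(\varphi)$ bijectively onto the set of probability measures $\nu$ such that
\begin{equation}\label{eq:nu}
\int f\,d\nu=\int f(y^u)g_u(y)\,\nu(dy)\qquad\text{for all }u\text{ and all }f\in C(\Sigma).
\end{equation}
\end{theorem}

\begin{proof}
The operators $\gamma_\Lambda$ preserve continuity. Hence, if $y_n\to y$, every limit point of $\mu_{y_n}$ is a fibre Gibbs measure on $\Omega_y$, and so $y\mapsto\mu_y$ is weakly continuous. This shows that $g_u$ is continuous. In the same way, $\gamma_\Lambda f(\omega)\to\mu_{\pi(\omega)}(f)$ as $\Lambda\uparrow\Z^2$, for every $f\in C(\Omega)$.

Since $F_u$ commutes with the replacement of $\xi_\Lambda$, we have $(\gamma_\Lambda f)(F_u\omega)\,\gamma_\Lambda G_u(\omega)=\gamma_\Lambda((f\circ F_u)G_u)(\omega)$. In the limit,
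\begin{equation}\label{eq:transport}
\mu_{y^u}(f)\,g_u(y)=\mu_y\bigl((f\circ F_u)G_u\bigr).
\end{equation}
For $f=G_v$ the right-hand side is $\mu_y(e^{\widehat H-\widehat H\circ F_vF_u})$, which gives \eqref{eq:cocycle}.

Let $\mu\in\G(\varphi)$ and $\nu=\M\mu$. The measure $\hat\mu$ is invariant under $\gamma_\Lambda$, and $\gamma_\Lambda$ commutes with multiplication by functions of $y$. Therefore almost all conditional measures of $\hat\mu$ given $y$ are fibre Gibbs measures, that is, $\hat\mu=\int\mu_y\,\nu(dy)$. In particular $\nu$ determines $\mu$. Furthermore,
\begin{equation}\label{eq:flip}
\hat\mu(f)=\hat\mu\bigl((f\circ F_u)G_u\bigr),\qquad f\in C(\Omega),
\end{equation}
and for functions of $y$ this is \eqref{eq:nu}.

Conversely, let $\nu$ satisfy \eqref{eq:nu} and define $\hat\mu=\int\mu_y\,\nu(dy)$. This measure is invariant under $\gamma_{\{u\}}$, and it satisfies \eqref{eq:flip} by \eqref{eq:transport}. Consider the conditional law of the cell $u$ given all other cells. The first property fixes the ratios between states with the same $y_u$, and the second fixes the ratio between $(y_u,\xi_u)$ and $(-y_u,\xi_u)$. Hence $\hat\mu$ is Gibbs for $\widehat H$, and $\nu\in\M\G(\varphi)$.
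\end{proof}

It remains to prove uniqueness on the fibres and to control the averages \eqref{eq:g}.

\section{Thermodynamic formalism on the fibres}

In Sections \ref{sec:systems} and \ref{sec:contraction} we take $\varphi=\varphi_\beta$ and write
\[
w=e^{4\beta}\in[1,6],\qquad k=w/2\le3 .
\]

\subsection{Fibres as systems of cells and links}\label{sec:systems}
Call a bond between different cells a \emph{link}. Every site lies on exactly two links. Relative to $\xi_u=\varnothing$, the four bonds inside a cell and the factor $q$ give the state $\xi_u=S$ the weight $W(S)w^{-|S|}$, where
\begin{equation}\label{eq:W}
W(S)=\begin{cases}
1&\text{if }|S|\le1,\\
k&\text{if $S$ is a pair of adjacent sites},\\
1/2&\text{if $S$ is a diagonal pair},\\
0&\text{if }|S|\ge3.
\end{cases}
\end{equation}
We need a class of models which is large enough to be reproduced by our recursion.

\begin{definition}
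A \emph{system} consists of block spins $y\in\Sigma$, a finite set of \emph{free} sites, and the following data.
\begin{enumerate}
\item[(i)] Every link with exactly one free end, called a \emph{boundary link}, has a value $\pm1$ at its other end. These values are arbitrary, even for two links meeting at the same site.
\item[(ii)] Every cell $u$ with free sites has a weight $W_u$ on the subsets of its free sites, of one of two kinds. A \emph{complete} cell has four free sites and $W_u=W$. A \emph{linear} cell has $W_u(\varnothing)=1$, $0<W_u(\{i\})\le3$, and $W_u(S)=0$ for $|S|\ge2$.
\end{enumerate}
The measure of the system gives a configuration of the free spins probability proportional to
\[
\prod_uW_u(\xi_u)\,w^{-|\xi_u|}\prod_e e^{\beta\sigma_e\sigma'_e}.
\]
Here $\xi_u$ is the set of free sites of $u$ with spin $-y_u$, the second product is over links with at least one free end, and $\sigma_e,\sigma_e'$ are the values at the two ends of $e$.
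\end{definition}

For each $\omega$, the functional $f\mapsto\gamma_\Lambda f(\omega)$ is the measure of a system with only complete cells.

\subsection{Decay of the influence of one link}\label{sec:contraction}
Consider two systems which differ only in the value on one boundary link $e$. Let $P,P'$ be their measures, and let $f$ be a $[0,1]$-valued function of the free spins in one cell $v$. Let $A_n$ be the supremum of $|P(f)-P'(f)|$ over all such choices in which the free end of $e$ lies in a cell $u$ with $d(u,v)\ge n$.

\begin{proposition}\label{prop:contract}
For all $n\ge0$ one has $A_n\le(11/12)^n$.
\end{proposition}

Recursions over discrepancies on single edges go back to Goldberg, Martin and Paterson \cite{GMP}; see also \cite{We,CG}. What is specific to the majority rule is the estimate inside a cell, in Steps 3 and 4 below.

\begin{proof}
Clearly $A_0\le1$. Let $n\ge1$, so that $u\ne v$, and put $A=A_{n-1}$. We will repeatedly fix sites of $u$. A link at such a site either becomes a boundary link whose free end lies in a cell at distance at least $n-1$ from $v$, or has no free end. In both cases, changing its value in a system changes the expectation of $f$ by at most $A$.

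Call the free end of $e$ site $1$, and let $e'$ be the other link at this site. We may assume that the value on $e$ is $-y_u$ for $P$ and $y_u$ for $P'$.

\smallskip
\emph{Step 1: the environment.}
Let $Q=P(\,\cdot\,|\,\xi_u=\varnothing)$. For a free site $i$ of $u$, let $\tau_i,\tau_i'$ be the values at the far ends of its two links, and put
\[
z_i=w^{-1}e^{-2\beta y_u(\tau_i+\tau_i')}\in(0,1],\qquad m_S=Q\Bigl(\prod_{i\in S}z_i\Bigr).
\]
Then $P(\xi_u=S)$ is proportional to $W_u(S)m_S$. We use nothing about the joint law of the $z_i$ except that they lie in $(0,1]$. In particular $m_\varnothing=1$, and $m_S$ does not increase when $S$ is enlarged.

Let $R=P(1\in\xi_u)/P(1\notin\xi_u)$. The corresponding ratio for $P'$ is $R/w$. Let $P_0$ and $P_1$ be the conditional measures given $1\notin\xi_u$ and $1\in\xi_u$; they are the same for $P$ and $P'$. Thus
\begin{equation}\label{eq:first}
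|P(f)-P'(f)|=\rho\,|P_0(f)-P_1(f)|,\qquad \rho=\frac R{1+R}-\frac R{w+R},
\end{equation}
and
\begin{equation}\label{eq:rho}
\rho\le\frac{5R}{(1+R)(6+R)},\qquad \rho\le\frac{\sqrt w-1}{\sqrt w+1}=\tanh\beta .
\end{equation}

\smallskip
\emph{Step 2: an intermediate measure.}
The measure $P_1$ belongs to a system in which site $1$ is no longer free and $e'$ has the value $-y_u$ at that site. Indeed, if $u$ was complete, its other three sites form a linear cell with weight $S\mapsto W(S\cup\{1\})$. If $u$ was linear, its other free sites are now fixed to $y_u$. Let $P_*$ be obtained from this system by changing the value on $e'$ to $y_u$. Then
\begin{equation}\label{eq:hybrid}
|P_1(f)-P_*(f)|\le A.
\end{equation}

Write $S=\xi_u\setminus\{1\}$. Given $S$, the spins outside $u$ have the same law under $P_0$ and $P_*$. Let $\Phi(S)$ be the expectation of $f$ under this law. Changing one link at a time, we obtain
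\begin{equation}\label{eq:lip}
|\Phi(S)-\Phi(S')|\le2A\,|S\triangle S'|.
\end{equation}
The laws of $S$ under $P_0$ and $P_*$ are proportional to $W_u(S)m_S$ and $W_u(S\cup\{1\})m_S$, with the same numbers $m_S$.

\smallskip
\emph{Step 3: linear cells.}
Here $S=\varnothing$ under $P_*$, and $|S|\le1$ under $P_0$. With $p=P_0(S\neq\varnothing)$, \eqref{eq:hybrid} and \eqref{eq:lip} give $|P_0(f)-P_1(f)|\le(1+2p)A$. Also
\[
R=W_u(\{1\})\,m_1\,(1-p)\le3(1-p).
\]
Hence
\[
|P(f)-P'(f)|\le\frac{5R}{(1+R)(6+R)}\cdot\frac{9-2R}3\,A\le\frac{11}{12}A.
\]
The last inequality amounts to $51R^2-103R+66\ge0$, and this quadratic has negative discriminant.

\smallskip
\emph{Step 4: complete cells.}
Number the sites cyclically, so that $3$ is diagonally opposite to $1$. Put
\[
s=m_2+m_4,\qquad Z=1+s+\tfrac12m_{24},\qquad Z'=1+ks,\qquad Y=m_3+km_{23}+km_{34}.
\]
Then
\[
p:=P_0(3\in S)=\frac Y{Y+Z},\qquad p':=P_*(3\in S)=\frac{m_3}{m_3+2Z'} .
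\]
Since $m_3\le Y$ and $Z\le2+s\le2Z'$, we have $p'\le p$. Couple the two events $\{3\in S\}$ monotonically, and compare the conditional expectations of $f$ in the three resulting cases.

(a) With probability $p-p'$, site $3$ is in $S$ for $P_0$ but not for $P_*$. Both conditional measures then belong to systems in which the sites $2,4$ form a linear cell, with the \emph{same} weights $W_u(\{2\})=W_u(\{4\})=k$. These systems differ only on the two links at site $3$, so the expectations differ by at most $2A$.

(b) With probability $p'$, site $3$ is in $S$ for both. Then $S=\{3\}$ for $P_*$, while for $P_0$ the set $S$ contains at most one further site. By \eqref{eq:lip}, the difference is again at most $2A$.

(c) With probability $1-p$, site $3$ is in $S$ for neither. The two conditional laws of $S$ on $\varnothing,\{2\},\{4\},\{2,4\}$ are
\[
\frac1Z\bigl(1,\,m_2,\,m_4,\,\tfrac12m_{24}\bigr)\qquad\text{and}\qquad\frac1{Z'}\bigl(1,\,km_2,\,km_4,\,0\bigr).
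\]
They agree given $|S|=1$. Couple the sizes monotonically, and take the sets equal when both sizes are $1$. The expected size of the symmetric difference is then
\[
c=\Bigl|\frac1Z-\frac1{Z'}\Bigr|+\frac{m_{24}}{2Z},
\]
and the expectations differ by at most $2cA$.

Together with \eqref{eq:hybrid}, the three cases give
\begin{equation}\label{eq:total}
|P_0(f)-P_1(f)|\le\bigl(1+2p+2(1-p)c\bigr)A .
\end{equation}

Note that $m_{24}\le s/2$, so $Z\le1+5s/4$. Suppose first that $Z>Z'$. Then $k<5/4$, so $w<5/2$ and $\rho<1/4$ by \eqref{eq:rho}. Moreover $c=1/Z'-(1-\frac12m_{24})/Z\le1$. Thus \eqref{eq:first} and \eqref{eq:total} give $|P(f)-P'(f)|\le\frac34A$.

Now suppose that $Z\le Z'$. Then
\[
c=\frac{ks}{Z'}-\frac sZ\le\frac{3s}{1+3s}-\frac{4s}{4+5s}\le\frac13,
\]
where the last inequality amounts to $6s^2-7s+4\ge0$. So the factor in \eqref{eq:total} is at most $(5+4p)/3$.

It remains to show that $p$ and $R$ cannot both be large. Since $k\le3$,
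\[
2Z-Z'\ge1-s+m_{24}=Q\bigl((1-z_2)(1-z_4)\bigr)\ge0 .
\]
Therefore
\begin{equation}\label{eq:tradeoff}
R=\frac{m_1+km_{12}+km_{14}+\frac12m_{13}}{Y+Z}\le\frac{Z'+\frac12m_3}{Y+Z}\le\frac{2Z+\frac12Y}{Y+Z}=2-\frac{3p}2 .
\end{equation}
It follows that $(5+4p)/3\le(31-8R)/9$, and so
\[
|P(f)-P'(f)|\le\frac{5R}{(1+R)(6+R)}\cdot\frac{31-8R}9\,A\le\frac{11}{12}A .
\]
The last inequality amounts to $193R^2-389R+198\ge0$. This holds because $389^2=151321$ is less than $4\cdot193\cdot198=152856$.

In all cases $A_n\le\frac{11}{12}A_{n-1}$.
\end{proof}

For $v\in\Lambda$, define the one-cell marginal $K_{\Lambda,v}:\Omega\to\C^\A$ by
\[
K_{\Lambda,v}(\omega)_a=\gamma_\Lambda\mathbf 1_{\{\xi_v=a\}}(\omega),
\]
and write $K^0_{\Lambda,v}$ when $\varphi=\varphi_\beta$. A change of $\xi_z$, for a cell $z\notin\Lambda$, affects at most eight boundary links. We thus obtain mixing which is uniform over all fibres.

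\begin{corollary}\label{cor:mixing}
If $\omega$ and $\omega'$ differ only in $\xi_z$, where $z\notin\Lambda$, then
\[
|K^0_{\Lambda,v}(\omega)-K^0_{\Lambda,v}(\omega')|\le16\,(11/12)^{d(v,z)-1}.
\]
\end{corollary}

\subsection{Complex perturbations}\label{sec:complex}
That mixing in all volumes implies analyticity is a principle due to Dobrushin and Shlosman \cite{DS}, and related expansions were applied to renormalization in \cite{HK,BCO}. We give a direct proof of the version we need. It is modelled on the recursion in the sampling algorithm of Anand and Jerrum \cite{AJ}.

Write $\varphi=\varphi_\beta+\psi$ with $\psi\in\F_\lambda$. Let $\tau$ be one of the maps $F_v$ or $\omega\mapsto\omega^\eta$, acting on a finite set of cells $B$. A term $\psi_X$ in a decomposition of $\psi$ has at most $4|B||X|$ translates which meet these cells. Each contributes to $\widehat H-\widehat H\circ\tau$ a function of a set of cells which contains $B\cup\{u\}$ and has $\ell$-size at most $\ell(X)+\ell(B\cup\{u\})$. So the contribution of $\psi$ is a bounded linear function of $\psi$ for the norm $\|\cdot\|_{u,\lambda/2}$. Consequently $e^{\widehat H-\widehat H\circ\tau}$ is an entire function of $\psi$ for this norm, bounded on bounded sets. The same is then true of $G_u$ and $Z_\Lambda$.

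We also use the identity
\begin{equation}\label{eq:chain}
\gamma_\Lambda f(\omega)=\sum_{a\in\A}K_{\Lambda,v}(\omega)_a\;\gamma_{\Lambda\setminus\{v\}}f(\omega^{v,a}),\qquad v\in\Lambda,
\end{equation}
where $\omega^{v,a}$ is $\omega$ with $\xi_v$ replaced by $a$.

\begin{proposition}\label{prop:complex}
There are $\varepsilon,\kappa>0$ such that, for $\|\psi\|_\lambda<\varepsilon$ and every finite $\Lambda$, the function $Z_\Lambda$ has no zeros, $\|K_{\Lambda,v}\|_\infty\le2$ for $v\in\Lambda$, and
\[
\|\gamma_\Lambda f\|_{u,2\kappa}\le\|f\|_{u,\lambda/2}\qquad\text{for all $u$ and $f$.}
\]
\end{proposition}

\begin{proof}
Fix a finite set of cells $V$. For $N\ge1$, say that $\mathcal P(N,t)$ holds if, for all $\Lambda\subset V$, the function $Z_\Lambda$ has no zeros and $\|K_{\Lambda,v}\|_{v,t}\le N$ for every $v\in\Lambda$.

\smallskip
\emph{Step 1.} We claim that $\mathcal P(N,t)$ implies, for $\Lambda\subset V$,
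\begin{equation}\label{eq:P}
|Z_\Lambda|\ge N^{-|\Lambda|},\qquad\|\gamma_\Lambda f\|_{u,t}\le\|f\|_{u,t+\log N}.
\end{equation}
The first bound holds because $Z_\varnothing=1$ and $Z_{\Lambda\setminus\{v\}}(\omega)/Z_\Lambda(\omega)$ is a component of $K_{\Lambda,v}(\omega)$.

For the second, it suffices to consider $f$ depending on a finite set $X\ni u$. Apply \eqref{eq:chain} successively to the cells $v_1,\dots,v_j$ of $X\cap\Lambda$, and note that $\gamma_{\Lambda\setminus X}f=f$. Insert a decomposition for each of the $j$ marginals. The term indexed by $X_1\ni v_1,\dots,X_j\ni v_j$ depends only on $X\cup X_1\cup\dots\cup X_j$, whose $\ell$-size is at most $\ell(X)+\sum_i\ell(X_i)$. Summing over the state of $v_j$ first, then over that of $v_{j-1}$, and so on, we see that its supremum norm is at most $\|f\|_\infty$ times the product of the supremum norms of the $j$ factors. Hence $\|\gamma_\Lambda f\|_{u,t}\le N^{|X|}e^{t\ell(X)}\|f\|_\infty$, as required.

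\smallskip
\emph{Step 2.} We choose constants which do not depend on $V$. Put $L=\ell(B_{r+1}(0))$ and $\delta=64(r+1)(11/12)^r$. Take $r$ so large that
\[
1/L\le\lambda/4,\qquad e\delta\le1/(8L).
\]
Take $0<\kappa\le\lambda/8$ with $e^{2\kappa L}(1+\frac1{8L})\le1+\frac1{4L}$. Finally, take $\varepsilon$ so small that, whenever $\|\psi\|_\lambda<\varepsilon$ and $v\in B\subset B_r(v)$, the function $Z_B$ has no zeros and
\[
\|K_{B,v}-K^0_{B,v}\|_{v,\lambda/2}\le1/(4L).
\]
This is possible by (F1), since there are only finitely many pairs $(B,v)$ up to translation.

\smallskip
\emph{Step 3.} For $t\le2\kappa$ we show that $\mathcal P(1+\frac1L,t)$ implies $\mathcal P(1+\frac1{2L},t)$. Let $B=\Lambda\cap B_r(v)$, so that $K_{\Lambda,v}=\gamma_\Lambda K_{B,v}$. Let $K'$ be obtained from $K^0_{B,v}$ by setting $\xi_z=\varnothing$ for all $z\in\Lambda$, and write
\[
K_{B,v}=K'+(K^0_{B,v}-K')+(K_{B,v}-K^0_{B,v}).
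\]
The first two terms depend only on $B_{r+1}(v)$. The first is a probability vector and is fixed by $\gamma_\Lambda$. The second is at most $\delta$ by Corollary \ref{cor:mixing}, because the only relevant cells which were reset are among the $4(r+1)$ cells at distance $r+1$ from $v$. Applying \eqref{eq:P} to the second and third terms, we get
\[
\|K_{\Lambda,v}\|_{v,t}\le e^{tL}+e^{tL}\Bigl(1+\frac1L\Bigr)^L\delta+\frac1{4L}\le1+\frac1{2L}.
\]

\smallskip
\emph{Step 4.} Suppose $\psi$ is local. Let $J$ be the set of $\alpha\in[0,1]$ for which $\mathcal P(1+\frac1L,2\kappa\alpha)$ holds for the perturbation $\alpha\psi$. All functions involved depend on one finite set of cells, and their decompositions may be restricted to that set by freezing the other coordinates. Hence the norms in $\mathcal P$ are continuous in $\alpha$ wherever the partition functions have no zeros.

The set $J$ contains $0$, where all these norms equal $1$. It is closed by the lower bound in \eqref{eq:P}, and it is open in $[0,1]$ by Step 3. Thus $1\in J$.

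A general $\psi$ is a limit of local ones. The bound $|Z_\Lambda|\ge2^{-|\Lambda|}$ passes to the limit, and then, by (F1), so does $\mathcal P(1+\frac1L,2\kappa)$. As $V$ was arbitrary, \eqref{eq:P} finishes the proof.
\end{proof}

\subsection{The renormalized Hamiltonian}\label{sec:ham}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\|\psi\|_\lambda<\varepsilon$ and $\|f\|_{0,\lambda/2}\le1$. By Proposition \ref{prop:complex} and (F3), a change of $\xi_z$ changes $\gamma_\Lambda f$ by at most $2e^{-2\kappa d(0,z)}$. The components of a marginal sum to $1$, so \eqref{eq:chain} gives
\[
\|\gamma_{\Lambda\cup\{z\}}f-\gamma_\Lambda f\|_\infty\le4e^{-2\kappa d(0,z)}.
\]
These bounds are summable in $z$. Hence $\gamma_\Lambda f$ converges uniformly as $\Lambda\uparrow\Z^2$, uniformly also in $\psi$ and $f$, and the limit depends only on $y$. For real $\psi$ this determines the integral of every local function under a fibre Gibbs measure. Such measures exist by compactness, so Theorem \ref{thm:fibre} applies.

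For complex $\psi$ define $g_0=\lim_\Lambda\gamma_\Lambda G_0$, in agreement with \eqref{eq:g}. By (F1), each $\gamma_\Lambda G_0$ is holomorphic in $\psi$. By Proposition \ref{prop:complex} and (F2), all these functions lie in one compact set for the norm $\|\cdot\|_{0,\kappa}$. On that set this norm and the supremum norm define uniformly equivalent metrics. The convergence therefore holds in $\|\cdot\|_{0,\kappa}$, uniformly in $\psi$. Setting $\xi\equiv\varnothing$, we conclude that $\psi\mapsto g_0$ is a holomorphic map into $\F_\kappa$.

At $\psi=0$ the function $g_0$ is strictly positive. After decreasing $\varepsilon$, the map $\psi\mapsto\log g_0$ is therefore bounded and holomorphic, by (F1).

We finish with the usual telescoping construction; cf.\ \cite{Su}. Order $\Z^2$ lexicographically, let $\check y$ equal $y$ at the points $u\le0$ and $+1$ elsewhere, and define
\[
\RG\varphi(y)=\mathbf 1_{\{y_0=-1\}}\log g_0(\check y).
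\]
This is the image of $\log g_0$ under a bounded linear map of $\F_\kappa$, so $\RG$ is bounded and holomorphic.

Let $\varphi$ be real. By uniqueness on the fibres, $g_u=g_0\circ T^u$. By \eqref{eq:cocycle}, there is a function $H'$ on the configurations with finitely many minus spins, vanishing on the all-plus configuration, such that
\begin{equation}\label{eq:Hprime}
H'(y)-H'(y^u)=\log g_u(y).
\end{equation}
Inserting the minus spins of $y$ in increasing order shows that $H'(y)=\sum_u\RG\varphi(T^uy)$. So the formal Hamiltonian of $\RG\varphi$ satisfies \eqref{eq:Hprime} on a dense set, and by continuity everywhere. Thus \eqref{eq:nu} is precisely the condition \eqref{eq:dlr} for $\nu\in\G(\RG\varphi)$, and Theorem \ref{thm:fibre} completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The Niemeijer--van Leeuwen transformation}
Let $\zeta=e^{i\pi/3}$, and let $\mathbb T=\Z+\zeta\Z$ be the triangular lattice. We define $\F_\lambda$ using its graph distance. The Ising model in a field $h$ has energy per site
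\[
\varphi_{\beta,h}(\sigma)=-\beta\sigma_0(\sigma_1+\sigma_\zeta+\sigma_{\zeta^2})-h\sigma_0,
\]
and its critical point is $e^{4\beta}=3$, $h=0$. The cells of \cite{NvL} are the triangles $\{u,u+1,u+\zeta\}$ with $u\in(1+\zeta)\mathbb T$. They form a triangular lattice again, and there are no ties.

\begin{theorem}\label{thm:tri}
Suppose $0\le\beta<\frac14\log4$ and $h\in\mathbb R$. Then the conclusion of Theorem \ref{thm:main} holds for the majority rule on these cells, with $\varphi_{\beta,h}$ in place of $\varphi_\beta$.
\end{theorem}

\begin{proof}
Number the sites $u,u+1,u+\zeta$ of a cell by $1,2,3$. Now $\A=\{\varnothing,\{1\},\{2\},\{3\}\}$ and $q\equiv1$. Theorem \ref{thm:fibre} and Sections \ref{sec:complex} and \ref{sec:ham} use only the product structure of $\Omega$, the nearest neighbour form of the unperturbed interaction between cells, polynomial growth of balls, and Corollary \ref{cor:mixing}. It thus suffices to prove that corollary with some constant and some exponential rate, and to adjust $\delta$ accordingly.

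Put $d_1=1+\zeta$, $d_2=\zeta-2$ and $d_3=1-2\zeta$. Site $i$ of the cell $u+d_i$ is adjacent to the two sites of the cell $u$ with numbers different from $i$. This accounts for all bonds between cells. Define $a_i,b_i:\A\to\{-1,1\}$ by
\[
a_i(S)=-1\iff i\in S,\qquad b_i(S)=-1\iff S\setminus\{i\}\neq\varnothing .
\]
The two bonds between $u$ and $u+d_i$ contribute
\[
\beta\,y_uy_{u+d_i}\bigl(1+b_i(\xi_u)\bigr)a_i(\xi_{u+d_i})
\]
to $-H$. So on a fibre, apart from one-cell terms, adjacent cells interact through a single link $\pm\beta\,b_ia_i$ between two variables with values $\pm1$. Each cell has six link variables $a_1,a_2,a_3,b_1,b_2,b_3$. The states $\varnothing$ and $\{i\}$ differ in three of them, and distinct states $\{i\}$ and $\{j\}$ differ in four.

Consider finite sets of cells with these links, with arbitrary positive one-cell weights, and with arbitrary values on the boundary links. Define $A_n$ as before, and let $n\ge1$. Changing a boundary link at the cell $u$ multiplies the odds of the corresponding link variable of $u$ by $e^{\pm4\beta}$. As in \eqref{eq:first} and \eqref{eq:rho}, the expectation of $f$ changes by at most $\tanh\beta$ times the difference of its conditional expectations given the two values of this variable.

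Two states of $u$ which differ in this variable differ in at most three others. Fixing $u$ and changing these links one at a time, we get $A_n\le3\tanh\beta\cdot A_{n-1}$. Finally, $3\tanh\beta<1$ exactly when $e^{4\beta}<4$, and a change of one boundary cell affects at most four boundary links.
\end{proof}

\subsection{Fibres which are not ferromagnetic}
For an Ising ferromagnet, the influence of the boundary in an arbitrary field is bounded by its influence in zero field \cite{DSS}. The following example shows why this does not apply to the fibres above.

Take one cell of the square lattice with all surrounding spins opposite to its block spin. Then $z_i=1$ for all $i$, and $\xi_u$ has the law $W/(6+2w)$. Each site lies in $\xi_u$ with probability $(w+\frac32)/(6+2w)$, and a diagonal pair does so with probability $\frac12/(6+2w)$. Since $(w+\frac32)^2>w+3$, diagonally opposite spins are negatively correlated at every temperature.

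\section{Conclusions and final remarks}

We have shown that two classical majority rules are free of the Griffiths--Pearce pathologies at the critical point of the two-dimensional Ising model. In both cases one renormalization step is a holomorphic map between spaces of exponentially decaying Hamiltonians, and it induces a bijection between the sets of Gibbs measures.

The results concern a single step. The decay rate $\kappa$ which we obtain is smaller than $\lambda$, and $\RG\varphi_{\beta_c}$ need not lie in the ball on which $\RG$ was constructed. We therefore make no claim about iteration or about a non-trivial fixed point. We also do not expect the bounds $e^{4\beta}\le6$ and $e^{4\beta}<4$ to be sharp.

The shape of the cells matters only for the contraction estimate. It would be interesting to know whether an inequality such as \eqref{eq:tradeoff} is strong enough for larger cells, or for $2\times2\times2$ cells in three dimensions.

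\begin{thebibliography}{99}

\bibitem{AJ} K. Anand and M. Jerrum, \emph{Perfect sampling in infinite spin systems via strong spatial mixing}, SIAM J. Comput. \textbf{51} (2022).

\bibitem{Arz} F. Arz, \emph{Cluster representation of renormalization group transformations and a rigorous proof for convergence of the RG-flow of the Ising model to trivial fixed points away from criticality}, arXiv:2608.18862.

\bibitem{BV} S. Berghout and E. Verbitskiy, \emph{On regularity of functions of Markov chains}, arXiv preprint (2021).

\bibitem{BCO} L. Bertini, E. N. M. Cirillo and E. Olivieri, \emph{Renormalization-group transformations under strong mixing conditions: Gibbsianness and convergence of renormalized interactions}, J. Stat. Phys. \textbf{97} (1999).

\bibitem{CG} Z. Chen and Y. Gu, \emph{Fast sampling of $b$-matchings and $b$-edge covers}, Proc. SODA (2024).

\bibitem{CO} E. N. M. Cirillo and E. Olivieri, \emph{Renormalization group at criticality and complete analyticity of constrained models: a numerical study}, J. Stat. Phys. \textbf{86} (1997).

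\bibitem{DSS} J. Ding, J. Song and R. Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields \textbf{186} (2023).

\bibitem{DS} R. L. Dobrushin and S. B. Shlosman, \emph{Completely analytical interactions: constructive description}, J. Stat. Phys. \textbf{46} (1987).

\bibitem{EFS} A. C. D. van Enter, R. Fern\'andez and A. D. Sokal, \emph{Regularity properties and pathologies of position-space renormalization-group transformations: scope and limitations of Gibbsian theory}, J. Stat. Phys. \textbf{72} (1993).

\bibitem{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.

\bibitem{GMP} L. A. Goldberg, R. Martin and M. Paterson, \emph{Strong spatial mixing with fewer colors for lattice graphs}, SIAM J. Comput. \textbf{35} (2005).

\bibitem{GP} R. B. Griffiths and P. A. Pearce, \emph{Mathematical properties of position-space renormalization-group transformations}, J. Stat. Phys. \textbf{20} (1979).

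\bibitem{HK} K. Haller and T. Kennedy, \emph{Absence of renormalization group pathologies near the critical temperature. Two examples}, J. Stat. Phys. \textbf{85} (1996).

\bibitem{Is} R. B. Israel, \emph{Banach algebras and Kadanoff transformations}, in: Random Fields (Esztergom, 1979), North-Holland, 1981.

\bibitem{K93} T. Kennedy, \emph{Some rigorous results on majority rule renormalization group transformations near the critical point}, J. Stat. Phys. \textbf{72} (1993).

\bibitem{K97} T. Kennedy, \emph{Majority rule at low temperatures on the square and triangular lattices}, J. Stat. Phys. \textbf{86} (1997).

\bibitem{K10} T. Kennedy, \emph{Renormalization group maps for Ising models in lattice-gas variables}, J. Stat. Phys. \textbf{140} (2010).

\bibitem{NvL} Th. Niemeijer and J. M. J. van Leeuwen, \emph{Wilson theory for spin systems on a triangular lattice}, Phys. Rev. Lett. \textbf{31} (1973).

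\bibitem{OL} M. Ould-Lemrabott, \emph{Effect of the block-spin configuration on the location of $\beta_c$ in two-dimensional Ising models}, J. Stat. Phys. \textbf{86} (1997).

\bibitem{Su} W. G. Sullivan, \emph{Potentials for almost Markovian random fields}, Comm. Math. Phys. \textbf{33} (1973).

\bibitem{Sw} R. H. Swendsen, \emph{Monte Carlo renormalization group}, Phys. Rev. Lett. \textbf{42} (1979).

\bibitem{We} D. Weitz, \emph{Counting independent sets up to the tree threshold}, Proc. STOC (2006).

\bibitem{Yin} M. Yin, \emph{Renormalization group transformations near the critical point: some rigorous results}, J. Math. Phys. \textbf{52} (2011).

\end{thebibliography}
\end{document}
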